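\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbI}{\mathbb{I}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hD}{\widehat{D}}
\newcommand{\CPbar}{\overline{\mathbb{CP}}{}^{2}}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}

\title{Knot surgery and higher-rank Donaldson invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\subsection{Background}

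Kronheimer \cite{K} extended Donaldson's invariants of a smooth $4$-manifold $X$ from bundles of rank $2$ to bundles of any rank $N$. Their values had been predicted by Mari\~no and Moore \cite{MM}, through a formula of degree $N-1$ in the Seiberg--Witten invariants. Here we determine how all of these invariants change under knot surgery. The answer is the predicted one.

Let $T\subset X$ be a torus with a trivialized neighborhood $S^1\times S^1\times D^2$, and let $K$ be a knot with exterior $M$. The manifold $X_K$ is formed by replacing this neighborhood with $S^1\times M$, matching the meridian to the second circle and the longitude to $\partial D^2$. There is a degree-one map $X_K\to X$, which we use to identify homology groups and homology orientations. Fintushel and Stern \cite{FS} found that knot surgery multiplies the Seiberg--Witten invariant by the Alexander polynomial $\Delta_K$, normalized to be symmetric with $\Delta_K(1)=1$. The main calculation of \cite{K} concerns the integer invariant $q^w$ defined by a zero-dimensional moduli space with first Chern class $w$. It gives
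\begin{equation}\label{eq:K}
 q^w(X_K)=q^w(X)\prod_{j=1}^{N-1}\Delta_K(\zeta^j),\qquad \zeta=e^{2\pi i/N},
\end{equation}
when $N$ is odd, $w\cdot T=1$, and the product is non-zero.

Culler \cite{Culler} later defined polynomial invariants from all the Chern classes of the universal bundle. Daemi and Xie \cite{DX} developed their gluing theory, and calculated them for elliptic surfaces when $N=3$. Daemi, Iida and Scaduto \cite{DIS} proved a structure theorem for $N=3$, and drew from \cite{MM} a conjectural relation between rank-$3$ instantons and the Alexander polynomial. For $N=2$, such a relation had been proved by Kronheimer and Mrowka \cite{KM-Alex} and by Lim \cite{Lim}, using Floer's exact triangle.

\subsection{Summary of results}

Fix $N\ge2$. Let $\bbA(X)$ be the free graded-commutative algebra on symbols $a_{(r)}$ of degree $2r-\dim a$, linear in $a\in H_{\le2}(X;\C)$, for $2\le r\le N$. As in \cite{DIS}, $a_{(r)}$ stands for the slant product $c_r(\mathbb P)/a$, where $\mathbb P$ is the universal $PU(N)$ bundle. When $a$ is a point we write $\beta_r$ for $a_{(r)}$. For $b_2^+(X)\ge2$ and $w\in H^2(X;\Z)$, the polynomial invariants form a linear map $D_{X,w}:\bbA(X)\to\C$. We use the orientation conventions of \cite{K}, and set
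\[
 \hD_{X,w}(z)=\sum_{k=0}^{N-1}D_{X,w}\bigl((\beta_2/N)^kz\bigr).
\]
This loses no information, because $D_{X,w}$ is supported in a single degree modulo $4N$.

Put $\sigma_j=2i\cos(\pi j/N)$ for $1\le j\le N-1$, and define numbers $b_r$ and $\ell_{j,r}$ by
\begin{align}
 \sigma^N+\sum_{r=2}^N b_r\sigma^{N-r}&=v^N+(-v)^{-N}\qquad(\sigma=v-v^{-1}),\label{eq:b}\\
 \sum_{r=2}^N\ell_{j,r}\sigma^{N-r}&=2\sin(\pi j/N)\prod_{k\ne j}(\sigma-\sigma_k).\label{eq:ell}
\end{align}
Thus $b_2=N$, and the matrix $(\ell_{j,r})$ is invertible. We say that $(X,w)$ has \emph{simple type} if
\begin{equation}\label{eq:simple}
 D_{X,w}\bigl((\beta_2^N-N^N)z\bigr)=0\quad\text{and}\quad \hD_{X,w}\bigl((\beta_r-b_r)z\bigr)=0
\end{equation}
for all $z$ and $r$. An integral class is \emph{coprime to $N$} if its pairing with some integral class is prime to $N$.

\begin{theorem}\label{thm:main}
Let $X$ be a closed, connected, oriented $4$-manifold with $b_2^+\ge2$. Let $T$ be a torus with trivialized neighborhood whose homology class is coprime to $N$, and let $K$ be a knot in an integral homology sphere. Then for every $w\in H^2(X;\Z)$, the pairs $(X,w)$ and $(X_K,w)$ have simple type, and
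\begin{equation}\label{eq:main}
 \hD_{X_K,w}(z\,e^{\Gamma})=\hD_{X,w}(z\,e^{\Gamma})\,
 \prod_{j=1}^{N-1}\Delta_K\Bigl(\zeta^{\,j\,w\cdot T}\exp\sum_{r=2}^N\ell_{j,r}\,\Gamma_r\cdot T\Bigr).
\end{equation}
This is an identity of formal power series in $\Gamma=\sum_r(\Gamma_r)_{(r)}$, where $\Gamma_r\in H_2(X;\C)$, and $z$ is any polynomial in the generators coming from $H_0$ and $H_1$.
\end{theorem}

The hypothesis on $T$ holds for every $N$ if $[T]$ is primitive, as it is whenever $X\setminus T$ is simply connected. For the polynomial invariants defined in \cite{K}, which involve only $r=2$, the formula reads
\[
 \hD_{X_K,w}(e^{h})=\hD_{X,w}(e^{h})\prod_{j=1}^{N-1}\Delta_K\bigl(\zeta^{\,j\,w\cdot T}e^{2\sin(\pi j/N)\,h\cdot T}\bigr).
\]
Its constant term gives \eqref{eq:K}, with its sign, for even as well as odd $N$ and whether or not the product vanishes. There is no condition on $w$, so the theorem includes the $SU(N)$ invariants. For these, the boundary of the surgery region carries only reducible flat connections, and the usual gluing theory does not apply along it.

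The proof has two main parts. In section~\ref{sec:eigen} we use orbifold instantons to obtain a differential equation on the curve $P(\sigma)=y\pm y^{-1}$, where $P$ is the Chern polynomial of $\mathbb P$. This equation produces the constants \eqref{eq:b} and \eqref{eq:ell}, and controls the dependence on $w$. Deriving recurrences from instantons singular along a surface is an idea of Kronheimer and Mrowka \cite{KM-II,KM-Str}. The curve is the Seiberg--Witten curve, which is attached to this kind of singularity in the physics literature \cite{GGS}, and \eqref{eq:b} is its degeneration studied in \cite{DS}.

In section~\ref{sec:coprime} we treat the case that $w\cdot T$ is prime to $N$. We express the effect of knot surgery as a character of the symplectic group, in the manner of Frohman and Nicas \cite{FN} and Donaldson \cite{D-TQFT}, and identify the character from its behavior under connected sum and cabling. Section~\ref{sec:all} then passes to arbitrary $w$. We have not removed the hypothesis on $[T]$: see section~\ref{sec:further}.

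\section{Floer homology}

\subsection{Gluing}\label{subsec:gluing}

We identify $w$ with a Poincar\'e dual cycle. For $w$ coprime to $N$, we have \cite{K,Culler,DX}
\begin{equation}\label{eq:blowup}
 D_{X,w}(z)=D_{X\#\CPbar,\,w+E}\bigl(E_{(2)}^{N-1}z\bigr),\qquad D_{X,w}(z)=D_{X\#\CPbar,\,w}(z),
\end{equation}
where $E$ is the exceptional class. For other $w$, the first formula is the definition of $D_{X,w}$. Replacing $w$ by $w+Nu$ changes at most the sign of $D_{X,w}$, and has no effect if $u\cdot u$ is even.

A closed, connected, oriented $3$-manifold $Y$ with a $1$-cycle $w$ is \emph{admissible} if $w$ is coprime to $N$. We use the following facts from \cite{KM-Knot} and \cite[\S3]{DX}. An admissible $Y$ has a Floer homology $I(Y)$, which is a finite-dimensional $\Z/2$-graded complex vector space. A cobordism $W$, equipped with a $2$-cycle, a homology orientation and an element of $\bbA(W)$, induces a linear map, and these maps satisfy the composition law. In particular $\bbA(Y)$ acts on $I(Y)$.

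Suppose that surfaces $\Gamma_r$ cross $Y$ in $1$-cycles $\mathbf l=(l_2,\dots,l_N)$. The same statements then hold for insertions $z\exp\sum t_r(\Gamma_r)_{(r)}$, provided that $I(Y)$ is replaced by the Fukaya--Floer homology $\bbI(Y,\mathbf l)$. This is a module over a local ring containing $\C[[t_2,\dots,t_N]]$. Its complex has the same generators as Floer's, has an odd differential, and reduces to Floer's complex modulo the maximal ideal.

If $Y$ separates a closed manifold, the invariant of that manifold is the pairing of the invariants of the two sides. The argument is local to the neck. When $Y$ does not separate, it gives instead $\pm N$ times the supertrace of the map induced by the complement of $Y$. The factor $N$ counts the gluings by central elements; compare \cite[\S5]{KM-Unknot} for $N=2$.

\subsection{A circle times a surface}

Let $\Sigma$ be a closed surface of genus $g\ge1$, and let $e$ be prime to $N$. Write $V_g$ for $I(S^1\times\Sigma)$, with $w$ equal to $e$ copies of $S^1$. Let $1\in V_g$ be the invariant of $D^2\times\Sigma$, and put $\alpha_r=\Sigma_{(r)}$. Let $\epsilon$ be the map induced by the product cobordism when a copy of $\Sigma$ is added to its $2$-cycle. Finally, let $\cN$ be the moduli space of stable bundles on $\Sigma$ of rank $N$, with fixed determinant of degree $e$. The following is proved in \cite[\S3]{DX}; see also \cite[\S2]{DIS}.
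\begin{itemize}
\item The operator $\epsilon$ is even, commutes with $\bbA(\Sigma)$, and satisfies $\epsilon^N=1$. If homogeneous elements $z\in\bbA(\Sigma)$ map to a basis of $H^*(\cN)$, then the elements $z\epsilon^k\cdot1$ with $0\le k<N$ are a basis of $V_g$.
\item The gluing pairing on $V_g$ is non-degenerate, and $\langle1,z\epsilon^k\cdot 1\rangle$ is the invariant $D_{S^2\times\Sigma,\,eS^2+k\Sigma}(z)$ for a metric with a long neck.
\end{itemize}
We therefore regard $V_g$ as a quotient algebra of $\bbA(\Sigma)[\epsilon]$. By an \emph{eigenvalue} we mean a simultaneous eigenvalue of $\epsilon$, the $\alpha_r$ and the $\beta_r$. Equivalently, it is an algebra homomorphism $\lambda:V_g\to\C$.

A diffeomorphism $\phi$ of $\Sigma$ fixing a disk acts on $V_g$ by $z\epsilon^k\mapsto\phi_*(z)\epsilon^k$. Since $Sp(2g,\Z)$ is Zariski dense in $Sp(2g,\C)$, this extends to an algebraic action of $Sp(2g,\C)$, which preserves the pairing.

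\begin{lemma}\label{lem:T4}
Let $w$ be coprime to $N$ on $T^4=S^1\times T^3$, and let $z$ be a polynomial in the $\beta_r$. If every $\Gamma_r$ lies in $[S^1]\times H_1(T^3)$, then $D_{T^4,w}(ze^\Gamma)=D_{T^4,w}(z)$. In particular, $\alpha_r=0$ in $V_1$.
\end{lemma}

\begin{proof}
The series $D_{T^4,w}(ze^\Gamma)$ on $H_2(T^4;\C)^{N-1}$ is invariant under the congruence subgroup of level $N$ in $SL(4,\Z)$, and hence under $SL(4,\C)$. The one-parameter subgroup with weights $(3,-1,-1,-1)$ contracts $[S^1]\times H_1(T^3)$ to zero. This proves the first claim. It follows that $\alpha_r\epsilon^k$ has trace zero on $V_1=\C[\epsilon]/(\epsilon^N-1)$ for every $k$, so $\alpha_r=0$.
\end{proof}

\subsection{Handles}

Let $g\ge2$, and let $\delta$ and $\delta'$ be curves in $\Sigma$ that meet once. Collapsing a neighborhood of their union gives a surface of genus $g-1$. Both $V_g$ and $V_{g-1}$ are modules over the algebra $\bbA'$ generated by $\epsilon$, the $\alpha_r$, the $\beta_r$, and the classes of curves disjoint from $\delta\cup\delta'$. Put $\Psi_\delta=\prod_{r=2}^N\delta_{(r)}$. Grade $V_g$ by the subgroup of $Sp(2g,\C)$ that gives $\delta$ weight $1$ and $\delta'$ weight $-1$. The extreme weights are $\pm(N-1)$, with weight spaces $\bbA'\Psi_\delta$ and $\bbA'\Psi_{\delta'}$.

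Attach a $2$-handle to $\Sigma\times I$ along $\delta$, and multiply by $S^1$. This cobordism induces a map $\pi_\delta:V_g\to V_{g-1}$, and the reversed cobordism induces the adjoint map $\iota_\delta$. Let $\tau_\delta$ be the Dehn twist along $\delta$.

\begin{lemma}\label{lem:handle}
The rule $z\mapsto z\Psi_\delta$ defines an isomorphism from $V_{g-1}$ to the top weight space of $V_g$, and
\[
 \iota_\delta\pi_\delta=\pm\lim_{n\to\infty}n^{1-N}\tau_\delta^{\,n}.
\]
\end{lemma}

\begin{proof}
The cobordism maps are $\bbA'$-linear in the graded sense. The map $\pi_\delta$ kills multiples of $\delta_{(r)}$, because $\delta$ bounds in the cobordism. The union of the cobordism with $D^2\times\Sigma$ is $(D^2\times\Sigma_{g-1})\#(S^1\times S^3)$, with $\delta'$ as the new circle. The second summand raises the dimension of the moduli spaces by $N^2-1$, which is the degree of $\Psi_{\delta'}$.

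Shrink the neck of this connected sum. Counting dimensions on the first summand shows that a proper subproduct of $\Psi_{\delta'}$ contributes nothing. For the full product, the same count shows that the limiting connections are flat on $S^1\times S^3$. These are unobstructed, and they form a copy of $SU(N)$ over each solution on the first summand. The classes $\delta'_{(r)}$ restrict to generators of the exterior algebra $H^*(SU(N))$. Hence $\pi_\delta$ vanishes on all but the lowest weight, and $\pi_\delta(\Psi_{\delta'})$ is a non-zero constant $c$.

By adjointness, $\iota_\delta$ takes values in the top weight space. Handle cancellation gives $\pi_{\delta'}\iota_\delta=\pm1$, so $V_{g-1}$ is a direct summand of that space. Now restrict to the generalized eigenspaces of an eigenvalue $\lambda$. There the top weight space is a cyclic module over a local ring, so it is indecomposable. If $\lambda$ occurs in $V_{g-1}$, then $\iota_\delta$ is therefore an isomorphism onto it, and $\iota_\delta(1)=\pm c^{-1}\Psi_\delta$. Thus $\iota_\delta\pi_\delta$ sends $\Psi_{\delta'}$ to $\pm\Psi_\delta$, with a sign independent of $\lambda$, and kills all other weights. The limit in the statement does the same.

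It remains to show that $\Psi_\delta$ has zero $\lambda$-component if $\lambda$ does not occur in $V_{g-1}$. Suppose otherwise. Then $\lambda$ occurs in $V_g$, so the lemma holds on the $\lambda$-part of $V_{g+1}$. If $\gamma,\gamma'$ are curves on the additional handle, it follows that
\[
 \iota_\delta\pi_\delta\iota_\gamma\pi_\gamma(\Psi_{\delta'}\Psi_{\gamma'})=\pm\Psi_\delta\Psi_\gamma\neq0
\]
there. But this composite factors through $V_{g-1}$, which is a contradiction.
\end{proof}

\section{Eigenvalues}\label{sec:eigen}

This section proves the following proposition. For $N=2$ it follows from the work of Mu\~noz \cite{Munoz}. For $N=3$, the description of the eigenvalues of $\alpha_r$ in (iii) is the main technical result of \cite{DIS}.

\begin{proposition}\label{prop:eigen}
\begin{enumerate}
\item[(i)] In $V_g$, the element $\epsilon$ is a polynomial in the $\alpha_r$ and $\beta_r$.
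\item[(ii)] For $e=1$, the eigenvalues of $\beta_2$ on $V_1$ are the $N$ numbers $N\zeta^k$. On the eigenline where $\beta_2=N$, we have $\beta_r=b_r$ for all $r$.
\item[(iii)] There is a constant $\eta$, depending only on $g$ and $e$, with the following property. If $\lambda$ is an eigenvalue on $V_g$ with $\lambda(\beta_r)=b_r$ for all $r$, then there are integers $a_1,\dots,a_{N-1}$ with $|a_j|\le g-1$ such that
\[
 \lambda(\alpha_r)=\sum_ja_j\ell_{j,r},\qquad\lambda(\epsilon)=\eta\,\zeta^{\sum ja_j}.
\]
\end{enumerate}
\end{proposition}

\subsection{Orbifold instantons}

Let $\check D$ be a disk with a cone point of angle $\pi$ at the origin, and let $\check S=\check D\cup D^2$, joined by a long neck. We consider orbifold $U(N)$ bundles on $\check D\times\Sigma$ and $\check S\times\Sigma$ which have degree $e$ on $\Sigma$ and isotropy $\mathrm{diag}(-1,1,\dots,1)$ along $\Sigma_0=0\times\Sigma$. On $\Sigma_0$ such a bundle splits as $L\oplus Q$, with $L$ of rank $1$. We write $m=\deg L$.

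The corresponding instantons are the singular instantons of \cite{KM-Knot} associated with the orbit $\mathbb{CP}^{N-1}$. We take from there compactness, orientability, transversality by perturbations supported away from $\Sigma_0$, and gluing along $S^1\times\Sigma$. As the holonomy has order two, we may use the cone angle $\pi$, as in \cite{KM-Unknot}. The local analysis is then the $\Z/2$-invariant part of the usual one.

A holomorphic orbifold bundle on $\check S\times\Sigma$ has two descriptions in terms of ordinary bundles on $\mathbb{CP}^1\times\Sigma$. Its invariant sections form a bundle $\cE_+$, whose restriction to $\Sigma_0$ has $L$ as a subbundle. Its invariant sections with at most a simple pole along $\Sigma_0$ form a bundle $\cE_-$, whose restriction has $L=\cE_-/\cE_+$ as a quotient. We fix the determinant on $\check D\times\Sigma$ so that, when the other half carries $\epsilon^k$,
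\[
 c_1(\cE_+)=eS^2+k\Sigma,\qquad c_1(\cE_-)=eS^2+(k+1)\Sigma.
\]
The instanton numbers $\kappa_\pm$ of $\cE_\pm$ satisfy $\kappa_--\kappa_+=e/N-m$. By Riemann--Roch, the moduli space $\cM$ has expected complex dimension
\begin{equation}\label{eq:dim}
 \dim_\C\cN+2N\kappa_\pm+\nu_\pm\mp Nm,\qquad\nu_\pm=\pm e-(N-1)(g-1),
\end{equation}
for either choice of sign. We use the complex orientations. By excision \cite{D-Or}, these are compatible with attaching bubbles, and they come from orientations on the two halves, the one on $D^2\times\Sigma$ being independent of $m$.

A bubble on $\Sigma_0$ is an invariant instanton on $\R^4$. If it has charge $c$, it lowers $\kappa_++\kappa_-$ by $c$, and so lowers the real dimension by $2Nc$. There are two kinds with $c=1$, which change $m$ to $m+1$ and to $m-1$. By the ADHM description \cite{DK}, the framed and centered instantons of each kind are parametrized by the non-zero vectors in one of the spaces $\Hom(L,Q)$ and $\Hom(Q,L)$.

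Let $\Sigma_1$ be a nearby parallel copy of $\Sigma_0$. There is a rank-$N$ bundle $\bbH$ on $\cM\times\Sigma$, whose fiber consists of the maps from $L$ at a point of $\Sigma_0$ to the whole bundle at the corresponding point of $\Sigma_1$. It is well defined because the center acts trivially on it. Let $\omega$ be the generator of $H^2(\Sigma)$, and write the K\"unneth decomposition
\begin{equation}\label{eq:x}
 c_1(\bbH)/N=\sigma+\chi+(e/N-m)\,\omega,\qquad\chi^2=-2\theta\omega.
\end{equation}
Here $\sigma,\theta\in H^2(\cM)$ and $\chi\in H^1(\cM)\otimes H^1(\Sigma)$.

We represent $\sigma$ and the components of $\chi$ in the usual way, using points and curves in general position on $\Sigma_0$. A bubble then removes constraints of total degree at most $2\le 2N-2$, so the usual counting argument applies. For each polynomial $f$ in these classes, $\check D\times\Sigma$ therefore has a relative invariant
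\[
 r_m(f)\in V_g.
\]

\subsection{The extreme terms}

\begin{lemma}\label{lem:extreme}
We have $r_m(\sigma^n)=0$ if $n+Nm<\nu_+$ or $n-Nm<\nu_-$. Furthermore, with signs independent of $m$ and $n$,
\[
 r_m(\sigma^n)=\begin{cases}\pm N^g&\text{if }n+Nm=\nu_+,\\ \pm(-1)^nN^g\epsilon&\text{if }n-Nm=\nu_-.\end{cases}
\]
\end{lemma}

\begin{proof}
It is enough to pair with elements $z\epsilon^k$ for which $\deg z\le\dim_\R\cN$. By \eqref{eq:dim}, the relevant moduli space on $\check S\times\Sigma$ has $2N\kappa_+\le n+Nm-\nu_+$. Its points correspond to stable orbifold bundles \cite{SW}. When the neck is long, stability means that the restriction to the general fiber $\Sigma$ is stable. Bogomolov's inequality then gives $\kappa_+\ge0$, with equality only if $\cE_+$ is a twist of the pull-back of some $\cE\in\cN$. This proves the first vanishing statement.

If $n+Nm=\nu_+$, the only contribution has $\kappa_+=0$, $k\equiv0$ mod $N$, and $z$ of top degree. The moduli space consists of pairs $L\subset\cE$. It is regular, as are its lower strata, because $H^1(\End_0\cE)\to H^1(\Hom(L,Q))$ is onto. The pairing is thus $\int_\cN z$ times the value of $\sigma^n$ on the space of line subbundles of degree $m$ in a general $\cE$.

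The Quot scheme of rank-one subsheaves compactifies this space. Its boundary strata record the bubbles, so the representatives of $\sigma^n$ avoid them. On the Quot scheme $\sigma=c_1(\cO(1))$. The Porteous formula evaluates $\sigma^n$ as the integral over the Jacobian of the total Chern class of $-R\Gamma(\cE\otimes L^{-1})$. This is $\int e^{N\theta}=N^g$, the classical count of \cite{Ghione}.

For the other extreme, apply the same argument to $L^*\subset\cE_-^*|_{\Sigma_0}$. Now $k\equiv-1$ and $\sigma=-c_1(\cO(1))$.
\end{proof}

\subsection{Recurrence relations}

Define polynomials with coefficients in $V_g$ by
\[
 P(\sigma)=\sigma^N+\sum_r\beta_r\sigma^{N-r},\qquad A(\sigma)=\sum_r\alpha_r\sigma^{N-r}.
\]
Extend $r_m$ linearly over these coefficients, and put $r_m^\pm=r_{m+1}\pm(-1)^Nr_{m-1}$. For $N=2$, the first relation below goes back to \cite{K-Obs}.

\begin{lemma}\label{lem:recurrence}
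For every polynomial $f(\sigma)$, the following hold modulo the ideal of $V_g$ generated by the odd classes:
\begin{align}
 r_m(Pf)&=r_m^+(f),\label{eq:R0}\\
 r_m(\theta P'f)&=g\,r_m^-(f),\label{eq:R1}\\
 r_m\bigl((A+(e/N-m)P'-\theta P'')f\bigr)&=r_m^-(f').\label{eq:R2}
\end{align}
\end{lemma}

\begin{proof}
Take $f=\sigma^n$, and pair with $z\epsilon^k$, representing the factors of $z$ on disjoint subsets of $D^2\times\Sigma$. To the moduli space $\cM$, add the two strata with a single bubble of charge $1$ on $\Sigma_0$:
\[
 \widehat\cM=\cM\cup(\cM_+\times\Sigma)\cup(\cM_-\times\Sigma).
\]
Here $\deg L=m\pm1$ on $\cM_\pm$. Apply the gluing theorem for one instanton \cite[Chapters 7 and 8]{DK} equivariantly. It shows that a neighborhood of each stratum is a bundle with fiber $\C^{N-1}$. So $\widehat\cM$ is an oriented manifold.

Let $Z_\pm\subset\widehat\cM\times\Sigma$ be the product of $\cM_\pm$ with the diagonal of $\Sigma\times\Sigma$. It has codimension $2N$. The bundle $\bbH$ is defined on the complement of $Z_+\cup Z_-$, where it lifts the $PU(N)$ bundle $\mathbb P|_{\Sigma_1}$. The latter is defined everywhere. The obstruction to extending the lift is a relative class of degree $3<2N$, so $\bbH$ extends too.

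Parallel transport from $\Sigma_0$ to $\Sigma_1$ gives a nowhere-zero section of $\bbH$ away from $Z_\pm$. Writing $x=c_1(\bbH)/N$, we obtain
\begin{equation}\label{eq:euler}
 x^N+\sum_{r=2}^Nc_r(\mathbb P|_{\Sigma_1})\,x^{N-r}=c_N(\bbH)=c_+[Z_+]+c_-[Z_-].
\end{equation}
The integer $c_\pm$ is the degree of the section on a small linking sphere. It is determined by the standard instanton being glued in, and so is independent of $m$, $k$ and the background connection.

On $\cM_\pm\times\Sigma\times\Sigma$, the class $x$ agrees off the diagonal with the corresponding class for $\cM_\pm$. Comparing degrees in \eqref{eq:x} shows that the difference is $\pm1$ times the diagonal. The diagonal has square $2-2g$, so restriction to $Z_\pm=\cM_\pm\times\Sigma$ sends
\begin{equation}\label{eq:restrict}
 \sigma\mapsto\sigma\pm\omega,\qquad\chi\mapsto\chi\mp2g\omega.
\end{equation}

We now multiply \eqref{eq:euler} by $z\sigma^n$ and by one of $\omega$, $\chi$ or $1$, and integrate. To justify this, cut down $\widehat\cM$ by $z$, and by representatives of $\sigma$ at distinct points $p_1,\dots,p_n$. In the three cases, this leaves a cycle of dimension $2N$, $2N$ or $2N-2$. An ordinary bubble lowers the dimension by $4N$ and removes constraints of degree at most $2N$. Bubbles on $\Sigma_0$ of total charge $c$ lower it by $2Nc$ and remove at most $2c$. So in the third case the cycle is compact. In the first two it is compactified by finitely many points. These have an ordinary bubble at a base-point of $z$, or (if $N=2$) bubbles at two of the $p_j$. We can support the classes from $H^1(\Sigma)$ and $H^2(\Sigma)$ away from the $p_j$. Over their support, $\bbH$ and its nowhere-zero section extend across the extra points, so \eqref{eq:euler} can be evaluated on the compactified cycle.

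Modulo terms containing an odd class of $\bbA(\Sigma)$, the left side of \eqref{eq:euler} is
\[
 P+\chi P'+\bigl(A+(e/N-m)P'-\theta P''\bigr)\omega.
\]
Together with \eqref{eq:restrict}, this gives the three relations, with $c_+r_{m+1}\pm c_-r_{m-1}$ in place of $r_m^\pm$. Finally, apply the first relation with $n+N+Nm=\nu_+$, and then with $n+N-Nm=\nu_-$. By Lemma~\ref{lem:extreme}, we find $c_+=1$ and $c_-=(-1)^N$.
\end{proof}

\subsection{Solving the recurrence}

Fix an eigenvalue $\lambda$, and apply it to the coefficients of $P$ and $A$. Let $C\subset\C\times\C^*$ be the curve
\[
 P(\sigma)=y+(-1)^Ny^{-1},
\]
and put $J=y-(-1)^Ny^{-1}$. The polynomial $J^2=P^2-4(-1)^N$ is not a square in $\C[\sigma]$, so $C$ is irreducible. It has two places at infinity, $\infty_+$ and $\infty_-$, where $y=\infty$ and $y=0$ respectively. At both, $1/\sigma$ is a local parameter, and $\sigma^ny^m$ has a pole of order $n\pm Nm$ at $\infty_\pm$. Consider the differential and the dual vector field
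\[
 \Omega=\frac{d\sigma}{J}=\frac{dy}{yP'},\qquad\xi=J\,\partial_\sigma+P'y\,\partial_y.
\]

Define $\rho(\sigma^ny^m)=\lambda(r_m(\sigma^n))$. By \eqref{eq:R0}, $\rho$ is a linear functional on $\cO(C)$. This ring has a basis $\sigma^ny^m$ with $0\le n<N$, and $\rho$ vanishes on all but finitely many basis elements, by Lemma~\ref{lem:extreme}.

For $f=\sum_{n<N}f_n(y)\sigma^n$, the trace of $f\Omega$ down to the $y$-line is $f_{N-1}(y)\,dy/y$. The pairing $(f,R)\mapsto(fR)_{N-1}$ is perfect over $\C[y^{\pm1}]$. There is therefore a unique $R\in\cO(C)$ with
\[
 \rho(f)=\Res_{\infty_-}fR\,\Omega=-\Res_{\infty_+}fR\,\Omega\qquad\text{for all }f.
\]
Lemma~\ref{lem:extreme} now determines the leading terms of $R$ in powers of $\sigma$:
\begin{quote}
$(*)$\quad At $\infty_+$, the leading term of $R$ is independent of $\lambda$. At $\infty_-$, it is $\lambda(\epsilon)$ times a term independent of $\lambda$.
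\end{quote}
Apply \eqref{eq:R2} to $P'f$, and eliminate $\theta$ by \eqref{eq:R1}. The result is
\[
 \rho\Bigl(\bigl(A+\tfrac eNP'\bigr)P'f-\xi(P'f)-gJP''f\Bigr)=0\qquad\text{for all }f\in\cO(C).
\]
Since $\xi(h)\Omega=dh$ has no residues, we can integrate by parts. We obtain
\begin{equation}\label{eq:ode}
 d\log R=g\,d\log P'-\frac eN\,d\log y-A\,\Omega.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:eigen}]
(i) By \eqref{eq:ode} and the first half of $(*)$, the polynomials $P$ and $A$ determine $R$. By the second half, they determine $\lambda(\epsilon)$. Being diagonalizable, $\epsilon$ is therefore a scalar on each simultaneous generalized eigenspace of the $\alpha_r$ and $\beta_r$. So it is a polynomial in them.

(ii) Here $g=e=1$, and $A=0$ by Lemma~\ref{lem:T4}. By \eqref{eq:ode}, $y=v^N$, where $v$ is the constant multiple of $P'/R$ that is asymptotic to $\sigma$ at $\infty_+$. The function $v$ has just one pole, which is simple, so it is a coordinate on the normalization of $C$. Hence $\sigma=v+c-q/v$ for some constants $c$ and $q$. Comparing coefficients in $P(\sigma)=v^N+(-v)^{-N}$ gives $c=0$, $q^N=1$ and $\lambda(\beta_2)=Nq$. By $(*)$, $\lambda(\epsilon)$ is a fixed multiple of $q^{-1}$. So the $N$ eigenvalues give $N$ different values of $q$. For $q=1$ we recover \eqref{eq:b}.

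(iii) Now $C$ is parametrized by $\sigma=v-v^{-1}$ and $y=v^N$. The two points $v_j^\pm=ie^{\pm\pi ij/N}$ have the same image in $C$, at which $\sigma=\sigma_j$. We have $P'=N\prod(\sigma-\sigma_j)$ and $\Omega=N\,dv/(vP')$. Write $\lambda(\alpha_r)=\sum a_j\ell_{j,r}$ with $a_j\in\C$. Since $v_j^+-v_j^-=-2\sin(\pi j/N)$, the definition \eqref{eq:ell} gives
\[
 -A\,\Omega=\sum_ja_j\,d\log\frac{v-v_j^+}{v-v_j^-}.
\]
Therefore
\[
 R=\text{const}\cdot v^{-e-g(N-1)}\prod_j(v-v_j^+)^{g+a_j}(v-v_j^-)^{g-a_j}.
\]
Because $R\in\cO(C)$, the exponents $g\pm a_j$ are non-negative integers, and $R(v_j^+)=R(v_j^-)$. One of the two exponents is positive, so both are, and $|a_j|\le g-1$. By $(*)$ the constant is independent of $\lambda$. The leading term at $v=0$ then shows that $\lambda(\epsilon)$ is a fixed multiple of $\prod(v_j^+/v_j^-)^{a_j}=\zeta^{\sum ja_j}$.
\end{proof}

For $a=(a_j)$, we write $V_{g,a}$ for the generalized eigenspace described in (iii). For $d\in\Z$ and $t=(t_2,\dots,t_N)$, we put
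\[
 x_j(d,t)=\zeta^{jd}\exp\sum_r\ell_{j,r}t_r,\qquad x^a=\prod_jx_j^{a_j}.
\]
For each fixed $d$, the functions $x_j(d,t)$ are algebraically independent over $\C[t]$. Writing $t\Sigma$ for $\sum t_r\Sigma_{(r)}$, we see that $\epsilon^de^{t\Sigma}$ has the single eigenvalue $\eta^dx(d,t)^a$ on $V_{g,a}$.

\section{Knot surgery in the coprime case}\label{sec:coprime}

Throughout this section we make the following assumption.
\begin{quote}
(H)\quad The trivialized neighborhood $T\times D^2$ extends to an embedding of $T\times U$ in $X$, where $U\supset D^2$ is an annulus, and $w$ is coprime to $N$ on $T\times U$.
\end{quote}
This holds if $w\cdot T$ is prime to $N$: shrink $D^2$, and choose $U$ inside the original disk. The extra generality is needed for cabling.

\begin{proposition}\label{prop:coprime}
If $b_2^+(X)\ge2$ and \textup{(H)} holds, then the conclusions of Theorem~\ref{thm:main} hold for $w$.
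\end{proposition}

\subsection{The 3-torus}

\begin{lemma}\label{lem:T3}
For an admissible $3$-torus and any $\mathbf l$, the module $\bbI(T^3,\mathbf l)$ is a sum of $N$ free modules $\bbI_k$ of rank one, with $\beta_2=N\zeta^k$ on $\bbI_k$. On $\bbI_0$ we have $\beta_r=b_r$.
\end{lemma}

\begin{proof}
Modulo $N$, the class $w$ is congruent to a primitive class, so $I(T^3)\cong V_1$ with $e=1$. There are $N$ flat connections, all non-degenerate, with relative indices divisible by $4$ \cite[\S6]{K}. The differential therefore vanishes, and $\bbI$ is free of rank $N$. By Lemma~\ref{lem:T4}, any polynomial in the $\beta_r$ has the same trace on $\bbI$ as on $V_1$. Proposition~\ref{prop:eigen}(ii) thus gives the characteristic polynomial of $\beta_2$, and then the action of $\beta_r$ on $\bbI_0$.
\end{proof}

It follows that $(X,w)$ has simple type whenever $X$ contains an admissible $3$-torus, and that $\hD_{X,w}$ is computed by gluing in the summand $\bbI_0$.

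\subsection{The multiplier}

We allow a more general operation than knot surgery. Let $M$ be a compact, connected, oriented $3$-manifold with boundary $S^1\times\partial D^2$. Let $F\subset M$ be a connected oriented surface with boundary $\mathrm{pt}\times\partial D^2$. These data give a map $M\to S^1\times D^2$, and so a map $X_M\to X$, where $X_M$ is formed by gluing in $S^1\times M$. We transfer $2$-cycles to $X_M$ by taking inverse images. When $M$ is not a knot exterior we make no choice of homology orientation, and our formulae hold up to sign.

Write $T^4=T\times B$, where $T=s_1\times s_2$ and $B=s_3\times s_4$ are products of circles. If $w$ is coprime to $N$ on a coordinate $3$-torus, then $\hD_{T^4,w}(1)\ne0$. Indeed, the complement of that $3$-torus induces an invertible map on $\bbI_0$. So we can define
\[
 \Theta_M(d,t)=\hD_{T^4_M,w_d}(e^{tB})\big/\hD_{T^4,w_d}(e^{tB}),\qquad w_d=T+dB+s_1\times s_3.
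\]

\begin{lemma}\label{lem:local}
Under \textup{(H)}, we have $\hD_{X_M,w}(ze^\Gamma)=\Theta_M(d,t)\,\hD_{X,w}(ze^\Gamma)$, where $d=w\cdot T$ and $t_r=\Gamma_r\cdot T$.
\end{lemma}

\begin{proof}
The manifold $(T\times U)_M$ is a cobordism from $T^3$ to itself. The map it induces commutes with $\beta_2$, so it acts on $\bbI_0$ by a scalar. The surgery multiplies $\hD$ by this scalar, which depends only on $M$ and on the $1$-cycles cut out on $T^3$ by $w$ and the $\Gamma_r$.

To evaluate the scalar, identify this $3$-torus with $T\times s_3$, and multiply the $1$-cycles by $s_4$ to obtain $2$-cycles in $T^4$. We may add $T+s_1\times s_3$ to $w$, since these two tori can be pushed off $T\times s_3$. The scalar is then the ratio of the invariants of $T^4_M$ and $T^4$. But now $T\times s_4$ is also admissible, so the same ratio depends only on the classes cut out on $T\times s_4$. These are the classes cut out by $w_d$ and the $t_rB$.
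\end{proof}

Two properties follow by performing the surgery in different ways. First, surgery on two parallel copies of $T$, using $M_1$ and $M_2$, is a single surgery using a manifold $M_1\natural M_2$, the analogue of the exterior of a connected sum. Thus
\begin{equation}\label{eq:sum}
 \Theta_{M_1\natural M_2}=\pm\Theta_{M_1}\Theta_{M_2}.
\end{equation}

Second, let $\gamma\subset S^1\times D^2$ be a $(p,1)$-curve on a torus parallel to the boundary, winding $p\ge1$ times around $S^1$ and framed by that torus. Let $M^{(p)}$ be obtained by gluing in $M$ in place of a neighborhood of $\gamma$. Surgery on $T$ using $M^{(p)}$ is the same as surgery on $S^1\times\gamma$ using $M$. This torus has class $p[T]$. If $w\cdot T=1$, it satisfies (H) for every $p$, since it lies in a $3$-torus parallel to $T\times\partial D^2$. Thus
\begin{equation}\label{eq:cable}
 \Theta_{M^{(p)}}(1,t)=\pm\Theta_M(p,pt).
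\end{equation}

We next express $\Theta_M$ as a trace. Let $F$ have genus $g$. The inverse image of $B$ in $T^4_M$ is the surface $\Sigma=F\cup B^\circ$ of genus $g+1$, where $B^\circ=B\setminus D^2$. Cutting along $s_1\times\Sigma$ gives a cobordism $W$. With the $2$-cycle $T$, it induces a map $\Phi_M$ on $V_{g+1}$, where $e=1$.

Adding $d\Sigma$ to the $2$-cycle composes this map with $\epsilon^d$. Adding $s_1\times s_3$ has no effect: the corresponding operator commutes with the generators of $V_{g+1}$, and it fixes $1$ because $s_1\times s_3$ bounds in $D^2\times\Sigma$. Since $(T^4_M,w_d)$ has simple type, we can compute $\hD$ by inserting $N$ times the polynomial in the $\beta_r$ that projects onto $\bigoplus_aV_{g+1,a}$. The constant $\eta$ is the same in genus $g+1$ as in genus $1$, by Lemma~\ref{lem:handle}. Therefore
\begin{equation}\label{eq:trace}
 \Theta_M(d,t)=\pm\sum_a\str(\Phi_M\mid V_{g+1,a})\;x(d,t)^a.
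\end{equation}

\subsection{Fibered manifolds}

For $\phi\in Sp(2g,\C)$, put $\Delta_\phi(x)=x^{-g}\det(x-\phi)$. Let $\phi\oplus1$ denote its extension by the identity of $H_1(B^\circ)$, and define the Laurent polynomial
\[
 h_g(\phi;x)=\sum_a\str(\phi\oplus1\mid V_{g+1,a})\,x^a.
\]
If $M$ is fibered, with fiber $F$ and monodromy $\phi$, then $\Theta_M=\pm h_g(\phi;x(d,t))$.

\begin{lemma}\label{lem:fibered}
We have $h_g(\phi;x)=\pm\prod_{j=1}^{N-1}\Delta_\phi(x_j)$, with a sign depending only on $g$.
\end{lemma}

\begin{proof}
The function $h_g$ is a regular class function of $\phi$. For $g=1$, write it as $h(u;x)$, where $u^{\pm1}$ are the eigenvalues of $\phi$. By \eqref{eq:sum}, and the Zariski density of $SL(2,\Z)^g$ in $SL(2,\C)^g$, we have
\begin{equation}\label{eq:product}
 h_g(\phi;x)=\pm\prod_{k=1}^gh(u_k;x)
\end{equation}
whenever $\phi$ has eigenvalues $u_1^{\pm1},\dots,u_g^{\pm1}$. The sign is constant, since the two sides are polynomials with the same square.

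The Laurent polynomial $h$ is symmetric under $u\mapsto u^{-1}$, and has four further properties.
\begin{enumerate}
\item[(a)] Its leading term in $u$ is $\pm u^{N-1}$, by Lemma~\ref{lem:handle}.
\item[(b)] It has degree at most $1$ in each $x_j$, by Proposition~\ref{prop:eigen}(iii).
\item[(c)] We have $h(1;x)\ne0$. To see this, take $M=S^1\times B^\circ$ and $w\cdot T=1$. Capping both ends of $(T\times U)_M$ with $T\times D^2$ gives $T^4$, whose invariant is non-zero. So $\Theta_M\neq0$.
\item[(d)] For every $p\ge1$, we have $\prod_{s^p=u}h(s;x)=\pm h(u;x_1^p,\dots,x_{N-1}^p)$. Indeed, let $M$ be fibered of genus $1$, with eigenvalues $u^{\pm1}$. Then $M^{(p)}$ is fibered of genus $p$, and its eigenvalues are the $p$-th roots of $u^{\pm1}$. So the identity follows from \eqref{eq:cable} and \eqref{eq:product} whenever $u+u^{-1}\in\Z$, and hence holds for all $u$.
\end{enumerate}

Let $y_1,\dots,y_{2N-2}$ be the roots of $h$, as a function of $u$, in an algebraic closure of $\C(x)$. By (a), they are non-zero, and their sum is a Laurent polynomial $\sum c_ax^a$. By (d),
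\[
 \sum_ky_k^{\,p}=\sum_ac_a(x^a)^p\qquad\text{for all }p\ge1.
\]
Distinct geometric progressions are linearly independent, so each root is one of the monomials $x^a$. By the symmetry in $u$,
\[
 h(u;x)=\pm\prod_{k=1}^{N-1}\bigl(x^{a(k)}+x^{-a(k)}-u-u^{-1}\bigr)
\]
for some vectors $a(k)\in\Z^{N-1}$. They are non-zero by (c), and $\sum_k|a(k)_j|\le1$ for each $j$ by (b). So, up to order and sign, they are the $N-1$ coordinate vectors. Substituting in \eqref{eq:product} proves the lemma.
\end{proof}

\subsection{Arbitrary knots}

\begin{lemma}\label{lem:knots}
If $M$ is the exterior of $K$, then $\Theta_M=\pm\prod_j\Delta_K(x_j(d,t))$.
\end{lemma}

\begin{proof}
Cut $M$ along a Seifert surface, and decompose the result into $k$ handles of index $1$ followed by $k$ handles of index $2$. Take $F$ to be the middle level, and let $g$ be its genus. Then $M$ is obtained from $F\times I$ by surgery on disjoint non-separating curves $\delta_1,\dots,\delta_k\subset F$, with their surface framings, followed by gluing the ends with a diffeomorphism $\phi$. Put $\tau=\prod\tau_{\delta_i}$. By Lemma~\ref{lem:handle},
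\[
 \Phi_M=\pm\,\phi\prod_i\iota_{\delta_i}\pi_{\delta_i}=\pm\lim_{n\to\infty}n^{-k(N-1)}\phi\tau^n.
\]
So Lemma~\ref{lem:fibered} gives $\Theta_M=\pm\prod_j\Delta(x_j)$, where $\Delta=\lim n^{-k}\Delta_{\phi\tau^n}$.

Let $\delta:\Z^k\to H_1(F)$ be given by the curves, and let $\delta^*:H_1(F)\to\Z^k$ be given by intersection with them. Then $\tau^n=1+n\delta\delta^*$, and hence
\[
 \Delta(x)=\pm x^{-g}\det\begin{pmatrix}x-\phi&\phi\delta\\ \delta^*&0\end{pmatrix}.
\]
This matrix presents the Alexander module of $K$. The generators are a basis of $H_1(F)$ and the meridians of the $\delta_i$, and the relations come from gluing the ends and from the $k$ surgery disks. As $\Delta$ is symmetric, it equals $\pm\Delta_K$.
\end{proof}

\subsection{The sign}

Let $\delta$ be a curve on a Seifert surface $F$ whose surface framing is its zero framing. Let $K_n$ be the knot obtained from $K$ by $1/n$ surgery on $\delta$, and let $M_n$ be its exterior. The manifolds $T^4_{K_n}$ are all obtained from one cobordism $W$, by gluing its ends with the powers $\tau^n$ of a Dehn twist along $\delta$.

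\begin{lemma}\label{lem:sign}
For fixed $d$, the multiplier $\Theta_{M_n}$ is a polynomial in $n$.
\end{lemma}

\begin{proof}
Since $\tau$ acts unipotently, it is enough to show that \eqref{eq:trace} holds for $\Phi_M\tau^n$ with a sign independent of $n$. This is so if we fix orientations for the moduli spaces on $W$ and orient those on $T^4_{K_n}$ by gluing. We must compare these orientations with the ones in \cite{K}.

The latter are defined at a connection which is a sum of $N$ line bundle connections. There the deformation operator is the sum of a complex-linear operator and $N-1$ copies of $D=d^*\oplus d^+$. Gluing respects complex orientations. So we need only check that an orientation for $D$ on $W$ induces homology orientations on the $T^4_{K_n}$ that all correspond to the same one on $T^4$.

Put $Y=s_1\times\Sigma$, and attach cylindrical ends to $W$. Let $D$ act on $1$-forms that converge exponentially to harmonic limits $\varrho_\pm\in H^0(Y)\oplus H^1(Y)$. For $u\in\R$, put
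\[
 D_u=(D,\;\varrho_+-\tau^u\varrho_-),\qquad\tau^u=1+u(\tau-1).
\]
Linear gluing identifies $\det D_n$ with the determinant line of $D$ on $T^4_{K_n}$. The orientations induced by gluing are those that extend continuously over all $u$.

The kernel of $D_u$ consists of harmonic forms. It is an extension by $\R$ of the kernel of the difference of restriction maps $i_+^*-\tau^ui_-^*:H^1(W)\to H^1(Y)$. This map vanishes on the three classes coming from $s_1\times B^\circ$. On the remaining summand it is a square matrix $H^1(M\setminus F)\to H^1(F)$, whose determinant is affine in $u$. The determinant is $\pm1$ at every integer, because $M_n$ is a homology circle, so it never vanishes. Hence $\ker D_u$ is independent of $u$.

The image of $D_u-D_0$ lies in the line of $H^1(Y)$ dual to $s_1\times\delta$. A self-dual form in the cokernel of $D_0$ pairs with this line through its period on that torus, which is null-homologous in $T^4_K$. So the image of $D_u$ is contained in that of $D_0$, and the two are equal because the indices and kernels agree.

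Thus the kernel and cokernel are both independent of $u$, and so is the continuous orientation. They are identified with the kernel and cokernel for $T^4$ by periods on cycles in $T\times B^\circ$, which the twist does not affect.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:coprime}]
By Lemmas \ref{lem:T3}, \ref{lem:local} and \ref{lem:knots}, it remains only to show that the sign in Lemma~\ref{lem:knots} is $+$. This is clear for the unknot. In a family $K_n$ as above, the Seifert matrix on a surface disjoint from $\delta$ is affine in $n$. So $\Theta_{M_n}$ and $\prod_j\Delta_{K_n}(x_j)$ are polynomials in $n$ with the same square, and the sign is independent of $n$.

Any knot in a homology sphere can be changed to the unknot in $S^3$ by a sequence of $\pm1$ surgeries on curves $\delta$ having linking number zero with it. For each such $\delta$, choose a disjoint Seifert surface and tube it to the boundary of a neighborhood of $\delta$. The zero-framed longitude of $\delta$ lies on the new surface, with the required framing. So none of these surgeries changes the sign.
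\end{proof}

\section{The non-coprime case}\label{sec:all}

We now complete the proof of Theorem~\ref{thm:main}. The first step is to vary $w$ along a surface of square zero.

\begin{lemma}\label{lem:vary}
Let $\Sigma\in H_2(X;\Z)$ have square zero, and suppose that $w\cdot\Sigma$ and $T\cdot\Sigma$ are both prime to $N$. Then \eqref{eq:simple}, for $X$ and for $X_K$, and \eqref{eq:main} hold whenever all the $2$-dimensional classes involved are orthogonal to $\Sigma$.
\end{lemma}

\begin{proof}
Represent $\Sigma$ by connected surfaces of the same genus $g\ge1$ in $X$ and $X_K$, and let $e=w\cdot\Sigma$. The classes allowed in the statement are carried by the complements of these surfaces. Any polynomial $z'$ in them therefore gives a relative invariant in $V_g$, and replacing $w$ by $w+k\Sigma$ inserts $\epsilon^k$ in the pairing. Choose $k_0$ with $(w+k_0\Sigma)\cdot T\equiv1$ mod $N$. Then Proposition~\ref{prop:coprime} applies to $w+k_0\Sigma$.

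By Proposition~\ref{prop:eigen}(i), each power of $\epsilon$ is a polynomial in the allowed classes $\Sigma_{(r)}$ and $\beta_r$. So \eqref{eq:simple} passes from $w+k_0\Sigma$ to every $w+k\Sigma$. Only the eigenspaces $V_{g,a}$ then contribute to $\hD$, and we have
\begin{equation}\label{eq:form}
 \hD_{X,\,w+k\Sigma}(z'e^{t\Sigma})=\eta^k\sum_ap_a(t)\,x(k,t)^a.
\end{equation}
The sum is finite, and the $p_a$ are polynomials independent of $k$. The same holds for $X_K$, with the same $\eta$.

Now replace $w$ by $w+k\Sigma$ and $\Gamma$ by $\Gamma+t\Sigma$ in \eqref{eq:main}. The argument of the $j$-th Alexander polynomial is multiplied by $x_j(k,t)^{\Sigma\cdot T}$. So each Taylor coefficient in $\Gamma$ of the difference between the two sides again has the form of the right side of \eqref{eq:form}. It vanishes for $k=k_0$. The functions $x(k_0,t)^a$ are linearly independent over $\C[t]$, so all its coefficients $p_a$ are zero. It therefore vanishes for $k=0$.
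\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Blow up $X$ at $N+6$ points away from $T$, with exceptional classes $E_1,E_2,\dots$, and add $E_1$ to $w$. By \eqref{eq:blowup}, it suffices to prove the theorem for the resulting pair, which we again call $(X,w)$.

Choose a class $u$ on the original manifold with $u\cdot T$ prime to $N$. Add a multiple of $E_1$ so that $w\cdot u\equiv1$ mod $N$, and then a multiple of $NT$ so that $u\cdot u\ge0$. Write $u\cdot u=n_2^2+\dots+n_5^2$ as a sum of four squares. Then $\Sigma=u+\sum_{i=2}^5n_iE_i$ satisfies the hypotheses of Lemma~\ref{lem:vary}.

For any $v\in H_2(X;\C)$, the class
\[
 \Sigma_v=2(v\cdot\Sigma)\,v-(v\cdot v)\,\Sigma
\]
has square zero. If $v$ is integral and $v\equiv E_6$ mod $N$, then $\Sigma_v\equiv\Sigma$ mod $N$, so the lemma applies to $\Sigma_v$ as well. Such $v$ are Zariski dense in $H_2(X;\C)$. For a null vector $S$ we have $\Sigma_{S+\Sigma}=2(S\cdot\Sigma)S$, so the corresponding classes $\Sigma_v$ are Zariski dense in the complex null cone.

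Each assertion of the theorem says that certain polynomials in $(\Gamma_2,\dots,\Gamma_N)$ vanish. For a non-zero null vector $S$, their vanishing on $(S^\perp)^{N-1}$ is a Zariski closed condition on $S$. It holds on a dense set, and therefore for every $S$. Since $b_2(X)\ge N+1$, any $N-1$ classes are orthogonal to some non-zero complex null vector. So the polynomials vanish identically.
\end{proof}

\section{Further thoughts}\label{sec:further}

The Mari\~no--Moore formula suggests that, for manifolds of simple type, \eqref{eq:main} should hold with no condition on the homology class of $T$. Our proof gives one further case. Suppose that the neighborhood of $T$ extends to an embedded $T\times U$, and that $T\times U$ contains some torus $T'$ whose class in $X$ is coprime to $N$. Then we can use $T'$ in place of $T$ to choose $\Sigma$ and $k_0$ in section~\ref{sec:all}, and the theorem follows for all $w$.

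We have not treated the remaining tori, for which no choice of $w$ makes a $3$-torus through $T$ admissible. For these, varying $w$ cannot remove the reducible flat connections, and one would presumably need an equivariant gluing theory along $T^3$.

\begin{thebibliography}{99}
\small

\bibitem{Culler} L. Culler, \emph{The blowup formula for higher rank Donaldson invariants}, Ph.D. thesis, MIT, 2014.

\bibitem{DIS} A. Daemi, N. Iida and C. Scaduto, \emph{Rank three instantons, representations and sutures}, arXiv:2402.10448.

\bibitem{DX} A. Daemi and Y. Xie, \emph{Sutured manifolds and polynomial invariants from higher rank bundles}, Geom. Topol. 24 (2020), 49--178.

\bibitem{D-Or} S. K. Donaldson, \emph{The orientation of Yang--Mills moduli spaces and $4$-manifold topology}, J. Differential Geom. 26 (1987), 397--428.

\bibitem{D-TQFT} S. K. Donaldson, \emph{Topological field theories and formulae of Casson and Meng--Taubes}, Geom. Topol. Monogr. 2 (1999), 87--102.

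\bibitem{DK} S. K. Donaldson and P. B. Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem{DS} M. R. Douglas and S. H. Shenker, \emph{Dynamics of $SU(N)$ supersymmetric gauge theory}, Nuclear Phys. B 447 (1995), 271--296.

\bibitem{FS} R. Fintushel and R. J. Stern, \emph{Knots, links, and $4$-manifolds}, Invent. Math. 134 (1998), 363--400.

\bibitem{FN} C. Frohman and A. Nicas, \emph{The Alexander polynomial via topological quantum field theory}, in Differential geometry, global analysis, and topology (Halifax, 1990), CMS Conf. Proc. 12, 27--40.

\bibitem{GGS} D. Gaiotto, S. Gukov and N. Seiberg, \emph{Surface defects and resolvents}, J. High Energy Phys. 09 (2013), 070.

\bibitem{Ghione} F. Ghione, \emph{Un probl\`eme du type Brill--Noether pour les fibr\'es vectoriels}, Lecture Notes in Math. 997, Springer, 1983, 197--209.

\bibitem{K-Obs} P. B. Kronheimer, \emph{An obstruction to removing intersection points in immersed surfaces}, Topology 36 (1997), 931--962.

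\bibitem{K} P. B. Kronheimer, \emph{Four-manifold invariants from higher-rank bundles}, J. Differential Geom. 70 (2005), 59--112.

\bibitem{KM-II} P. B. Kronheimer and T. S. Mrowka, \emph{Gauge theory for embedded surfaces, II}, Topology 34 (1995), 37--97.

\bibitem{KM-Str} P. B. Kronheimer and T. S. Mrowka, \emph{Embedded surfaces and the structure of Donaldson's polynomial invariants}, J. Differential Geom. 41 (1995), 573--734.

\bibitem{KM-Alex} P. B. Kronheimer and T. S. Mrowka, \emph{Instanton Floer homology and the Alexander polynomial}, Algebr. Geom. Topol. 10 (2010), 1715--1738.

\bibitem{KM-Knot} P. B. Kronheimer and T. S. Mrowka, \emph{Knot homology groups from instantons}, J. Topol. 4 (2011), 835--918.

\bibitem{KM-Unknot} P. B. Kronheimer and T. S. Mrowka, \emph{Khovanov homology is an unknot-detector}, Publ. Math. IH\'ES 113 (2011), 97--208.

\bibitem{Lim} Y. Lim, \emph{Instanton homology and the Alexander polynomial}, Proc. Amer. Math. Soc. 138 (2010), 3759--3768.

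\bibitem{MM} M. Mari\~no and G. Moore, \emph{The Donaldson--Witten function for gauge groups of rank larger than one}, Comm. Math. Phys. 199 (1998), 25--69.

\bibitem{Munoz} V. Mu\~noz, \emph{Ring structure of the Floer cohomology of $\Sigma\times S^1$}, Topology 38 (1999), 517--528.

\bibitem{SW} B. Steer and A. Wren, \emph{The Donaldson--Hitchin--Kobayashi correspondence for parabolic bundles over orbifold surfaces}, Canad. J. Math. 53 (2001), 1309--1339.

\end{thebibliography}

\end{document}
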